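\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\newtheorem{secc}{}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rema}{Remark}
\newtheorem{defn}{Definition}
\newtheorem{cor}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\re}{\operatorname{Re}}
\def\carre{\hfill $\Box$}

\begin{document}
\title{On the denseness of the values of $L$-functions on the critical line.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a primitive Dirichlet character $\chi$ and a real number $\tau$, the product $\zeta(s)L(s+i\tau,\chi)$ is an $L$-function of degree two, and its restriction to the critical line is a curve in the complex plane. Ramachandra asked whether the corresponding curve for $\zeta$ is dense. As far as we know, no function of the Selberg class has been shown to have this property.

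We prove unconditionally that a given disc is avoided by at most finitely many of the curves $\zeta(\half+it)L(\half+it+i\tau,\chi)$. Hence all but countably many of them are dense. This answers the question for the $L$-functions of all but countably many Eisenstein series, and gives examples in the Selberg class. It also shows that every disc is visited by the Dedekind zeta functions of all but finitely many quadratic fields. The case of $\zeta$ itself remains open.
\end{abstract}

\begin{secc}\rm Let $\Psi$ be the set of the functions $\psi(n)=\chi(n)n^{-i\tau}$, where $\chi$ is a primitive Dirichlet character of conductor $q\geq 1$ and $\tau\in\R$. To $\psi\in\Psi$ we attach
$$L(s,\psi)=\sum_{n\geq 1}\frac{\psi(n)}{n^s}=L(s+i\tau,\chi),$$
so that $\psi=1$ gives the Riemann zeta function. We call $(q,\tau)$ the {\it type} of $\psi$. Only finitely many elements of $\Psi$ have a given type. Our subject is the curve $t\mapsto F(\half+it)$ when $F$ is a finite product of such functions.

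\begin{defn}\rm Let $D\subset\C$ be an open disc that does not contain $0$, and let $N(F,D,T)$ be the number of connected components of $\{t\in(0,T): F(\half+it)\in D\}$. We say that $F$ {\it frequents} $D$ if
$$\limsup_{T\to\infty}\frac{N(F,D,T)}{T\log T}>0 .$$
\end{defn}

Such a function enters $D$ at arbitrarily large heights. Along a sequence of values of $T$, the number of its visits is at least a constant times the number of its zeros. Our main result is the following.

\begin{theorem}\label{main} Let $F(s)=L(s,\varphi_1)\cdots L(s,\varphi_d)$ with $d\geq 1$ and $\varphi_1,\ldots,\varphi_d\in\Psi$, and let $D$ be an open disc that does not contain $0$. Then $F(s)L(s,\psi)$ frequents $D$ for all but finitely many $\psi\in\Psi$.
\end{theorem}

No hypothesis is made on the zeros. Every nonempty open set contains a disc with rational centre and radius that avoids the origin. Applying the theorem to each of these discs, we get

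\begin{cor}\label{countable} Let $F$ be as in theorem \ref{main}. For all but countably many $\psi\in\Psi$, the set $\{F(\half+it)L(\half+it,\psi): t\geq t_0\}$ is dense in $\C$ for every $t_0$.
\end{cor}
\end{secc}

\begin{secc}\rm Bohr and Courant \cite{BC} showed that $\zeta(\sigma+i\R)$ is dense in $\C$ for $1/2<\sigma\leq 1$. Under the Riemann hypothesis it is not dense for $\sigma<1/2$, by a theorem of Garunk\v{s}tis and Steuding \cite{GS}. The question for $\sigma=1/2$ goes back to Ramachandra in 1979, see \cite[\S 11.13]{Ti} and the introduction of \cite{KN}. On this line the values have no limiting distribution: most of them are very large or very small.

Kowalski and Nikeghbali \cite{KN} derived a positive answer from a form of the moment conjectures, and proved analogues for random matrices and for families of $L$-functions over finite fields. Their hypothesis was weakened in \cite{DKN}. Unconditionally, Kalpokas, Korolev and Steuding \cite{KKS} showed that $\zeta(\half+it)$ takes arbitrarily large values in every direction. Denseness on the critical line has also been studied, by Mishou and by Endo, for multiple zeta functions with equal arguments, which have no Euler product (see \cite{En}). We know of no earlier $L$-function, automorphic or in the Selberg class, for which the question was answered. Theorem \ref{main} provides many.

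\begin{cor}\label{examples} {\rm (a)} For each primitive character $\chi$ and all but countably many $\tau\in\R$, the values of $\zeta(s)L(s+i\tau,\chi)$ on the critical line are dense in $\C$. In particular the Selberg class contains functions with this property.

{\rm (b)} For all but countably many $\tau\in\R$, the same holds for $\zeta(s+i\tau)\zeta(s-i\tau)$, the $L$-function of the Eisenstein series $E(z,\half+i\tau)$ of the modular group.

{\rm (c)} Given a nonempty open set $\Omega\subset\C$, there are only finitely many quadratic fields $K$ such that $\zeta_K(\half+i\R)$ does not meet $\Omega$.
\end{cor}

\begin{proof} Take $F=\zeta$. Then (a) is a case of corollary \ref{countable}, and the product belongs to the Selberg class whenever $\chi$ has conductor $q>1$. For (b), take $\psi(n)=n^{2i\tau}$ and translate $t$ by $\tau$. For (c), apply theorem \ref{main} to a disc in $\Omega\setminus\{0\}$, and recall that $\zeta_K(s)=\zeta(s)L(s,\chi_K)$, where the primitive character $\chi_K$ determines $K$.
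\end{proof}
\end{secc}

\begin{secc}\rm We do not settle Ramachandra's question for $\zeta$ itself. The next remarks describe the limits of the method.

\begin{rema}\rm The proof uses a zero of $F$ for many products $F(s)L(s,\psi)$ at once. It shows that the exceptional $\psi$ in theorem \ref{main} fall into a number of types that is bounded in terms of $F$ and $D$, but it does not locate them. We expect that there are none. However, we cannot exclude any value of $\tau$ given in advance from the exceptional sets of corollary \ref{examples}.
\end{rema}

\begin{rema}\rm In corollary \ref{examples} (c) the finite set of fields depends on $\Omega$. Thus the curves $\zeta_K(\half+i\R)$ become dense as the discriminant grows, but we do not prove that any one of them is dense.
\end{rema}

\begin{rema}\rm To treat a single function in the same way, one would need to know in which directions its curve leaves the origin. For $\zeta$ this amounts to knowing the position of the zeros relative to the Gram points, which is an open problem, see \cite{AR}.
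\end{rema}
\end{secc}

\begin{secc}\rm \label{classical} We shall use two classical results. From now on $T$ tends to infinity and
$$\ell=\log T,\qquad V=\sqrt{\half\log\log T},\qquad x=T^{1/\log\log T}.$$
We write $\PP$ and $\E$ for probability and expectation when $t$ is uniformly distributed in $[T,2T]$. A bounded translation of $t$ changes a probability by $O(1/T)$.

Write the functional equation on the critical line as $L(\half+it,\chi)=e^{-2i\vartheta_\chi(t)}L(\half-it,\bar\chi)$, with $\vartheta_\chi$ real and smooth, and put $\vartheta_\psi(t)=\vartheta_\chi(t+\tau)$. The Hardy function
$$Z_\psi(t)=e^{i\vartheta_\psi(t)}L(\half+it,\psi)$$
is real. Stirling's formula gives $\vartheta_\psi'(t)=\half\log t+O(1)$ and
\begin{equation}\label{stirling}
\vartheta_\psi(t)=\theta(t)+\omega_\psi(t)+O(1/t),
\end{equation}
where
$$\theta(t)=\frac t2\log\frac{t}{2\pi e},\qquad \omega_\psi(t)=\frac t2\log q+\frac\tau2\log t+c_\psi ,$$
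and $c_\psi$ is a real constant. The first result is the approximate functional equation, due to Hardy and Littlewood for $q=1$.

\vspace{0.2cm}

\noindent {\bf Theorem A} (\cite[Theorem 4.15]{Ti}, \cite{La}). {\sl For large $t$, and for $N_1,N_2\geq 1$ with $2\pi N_1N_2=q(t+\tau)$,
$$Z_\psi(t)=e^{i\vartheta_\psi(t)}\sum_{n\leq N_1}\frac{\psi(n)}{n^{1/2+it}}+e^{-i\vartheta_\psi(t)}\sum_{n\leq N_2}\frac{\overline{\psi(n)}}{n^{1/2-it}}+O\big((N_1^{-1/2}+N_2^{-1/2})\log t\big).$$}

\noindent For fixed $\chi$, this estimate and (\ref{stirling}) are uniform for bounded $\tau$, since they come from the case $\tau=0$ by a translation.

The second result is the approximation that underlies Selberg's central limit theorem. Put
$$U_\psi(t)=\frac1V\,\re\sum_{p\leq x}\frac{\psi(p)}{p^{1/2+it}} .$$

\noindent {\bf Theorem B} (Selberg \cite{Se2}; see also \cite{BH,RS,HW}). {\sl For every $\psi\in\Psi$, the difference $V^{-1}\log|L(\half+it,\psi)|-U_\psi(t)$ tends to $0$ in probability.}

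\vspace{0.2cm}

These references take $\tau=0$, which again suffices. They use longer sums, sometimes including prime powers or taken slightly to the right of the critical line. By the mean value theorem for Dirichlet polynomials, the real parts of those sums differ from $VU_\psi$ by $o(V)$ in $L^2(\PP)$.
\end{secc}

\begin{secc}\rm We begin the proof of theorem \ref{main} with two elementary facts on the $U_\psi$. Let $X(p)$, for $p$ prime, be independent random variables, uniform on the unit circle, and extend $X$ multiplicatively to the positive rationals. Expectation with respect to $X$ is denoted by ${\bf E}$. Recall that, by the prime number theorem in arithmetic progressions,
\begin{equation}\label{orth}
\sum_{p\leq y}\frac{\psi(p)\overline{\psi'(p)}}{p}=O(1)\quad (y\to\infty)\qquad\text{for distinct }\psi,\psi'\in\Psi .
\end{equation}

\noindent {\bf 5.a.} If $\psi_1,\ldots,\psi_m\in\Psi$ are distinct, then $(U_{\psi_1},\ldots,U_{\psi_m})$ converges, in law and in all moments, to a vector of independent standard Gaussian variables.

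\vspace{0.1cm}

Indeed $x=T^{o(1)}$, so replacing $p^{-it}$ by $X(p)$ changes any fixed mixed moment by $o(1)$. We then have sums of independent centred vectors of size $O(1/V)$. Their covariance matrix tends to the identity by (\ref{orth}) and Mertens' theorem.

\vspace{0.2cm}

\noindent {\bf 5.b.} For fixed $h$, the difference $U_\psi(t+h/\ell)-U_\psi(t)$ tends to $0$ in probability.

\vspace{0.1cm}

Its mean square is $\ll (h/V\ell)^2\sum_{p\leq x}(\log p)^2/p=o(1)$.

\vspace{0.2cm}

Next we introduce Selberg's mollifier \cite{Se1}, with a smooth cutoff. Fix a smooth function $g:\R\to[0,1]$, supported in $[-1/100,1/100]$, with $g(0)=1$. Define $\beta(n)$ by $\zeta(s)^{-1/2}=\sum\beta(n)n^{-s}$. Then $|\beta(n)|$ is at most the $n$-th coefficient of $\zeta(s)^{1/2}$, hence at most $1$. Let
$$M_\psi(s)=\sum_{n\geq1}\frac{\beta(n)\psi(n)}{n^s}\,g\Big(\frac{\log n}{\ell}\Big),\qquad \xi_\psi(t)=Z_\psi(t)\,|M_\psi(\half+it)|^2 .$$
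When $\psi_1,\ldots,\psi_m$ are given, we write $\vartheta_j,\omega_j,U_j,\xi_j$ and $(q_j,\tau_j)$ for the objects attached to $\psi_j$.
\end{secc}

\begin{secc}\rm The plan is as follows. Suppose that a product of $L$-functions is large at $\half+it$ and vanishes at a point whose distance to $\half+it$ is a small fraction of $1/\ell$. In between, its Hardy phase has no time to turn. The curve therefore runs towards the origin almost along a ray, and it crosses $D$ if the ray points in the right direction.

The factor $F$ supplies both the zero and the large value, for a positive proportion of $t$ (\S\ref{szeros}). We have no control on the direction at these points, and it is the factor $L(s,\psi)$ that corrects it. We show in \S\ref{sdirections} that, given sufficiently many $\psi_j$, for most $t$ the numbers $L(\half+it,\psi_j)$ that are not too small point in nearly all directions. Modulo $\pi$ their arguments are explicit, by (\ref{stirling}). The difficulty lies in the signs of the Hardy functions, which could send all the useful rays to $-D$ instead of $D$. Selberg \cite{Se1} found sign changes by showing that $\xi_\psi$ has a small average over short intervals. We average over the functions $\psi_j$ at a fixed height instead, with weights that record their phase and their size. The required estimate is

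\begin{prop}\label{key} For every real polynomial $w$ there is a constant $C_w$, depending only on $w$, with the following properties.
\begin{itemize}
\item[(i)] If $\psi_1,\ldots,\psi_m\in\Psi$ are distinct and $r$ is an odd integer, then
$$\limsup_{T\to\infty}\ \E\,\Big|\sum_{j=1}^m e^{ir\vartheta_j}\,\xi_j\,w(U_j)\Big|^2\leq C_w\,m .$$
\item[(ii)] For $\psi\in\Psi$ and $m\geq1$ there are $h_1,\ldots,h_m\geq 0$, independent of $T$, such that
$$\limsup_{T\to\infty}\ \E\,\Big|\sum_{j=1}^m \xi_\psi(t+h_j/\ell)\Big|^2\leq C_1\,m ,$$
where $C_1$ is the constant for $w=1$.
\end{itemize}
\end{prop}

It is essential that $C_w$ does not depend on the $\psi_j$. The proof is a mean value computation based on theorem A, and is given in the appendix. Note that (i) with $m=1$ gives $\limsup\E\,\xi_\psi^2\leq C_1$.
\end{secc}

\begin{secc}\rm \label{szeros} We draw two consequences of proposition \ref{key}.

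\vspace{0.2cm}

\noindent {\bf 7.a.} There is an absolute constant $C_0$ such that, for all $\psi\in\Psi$ and $0<\delta<1$,
$$\limsup_{T\to\infty}\PP(|\xi_\psi|<\delta)\leq \frac{C_0}{\log(1/\delta)} .$$

Let $f(s)=L(s,\psi)M_\psi(s)^2$, so that $|f(\half+it)|=|\xi_\psi(t)|$. The Dirichlet series of $f$ starts with $1$, and its coefficients are bounded by those of $\zeta(s)^2$. Hence $|f(3+it)-1|\leq\zeta(3)^2-1<1/2$. Apply Littlewood's lemma \cite[\S 9.9]{Ti} to $f$ on the rectangle $\half\leq\re s\leq3$, $T\leq \operatorname{Im} s\leq 2T$, which contains no pole for large $T$. The zeros give a nonnegative contribution. Since $f$ is bounded by a power of $T$ at bounded distance from the rectangle, Jensen's formula shows as usual that $\arg f=O(\ell)$ on the horizontal sides (cf.\ \cite[\S 9.4]{Ti}). Therefore $\E\log|\xi_\psi|\geq-\log2-o(1)$, and
$$\E\log^-|\xi_\psi|\leq \E\log^+|\xi_\psi|+\log 2+o(1)\leq \sqrt{C_1}+\log 2+o(1).$$
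Markov's inequality gives the claim.

\vspace{0.2cm}

\noindent {\bf 7.b.} For $\psi\in\Psi$ and $\kappa>0$ there is $H>0$ such that, for all large $T$, the function $Z_\psi$ has a zero in $[t,t+H/\ell]$ with probability at least $1-\kappa$.

\vspace{0.1cm}

For $\zeta$ this is a theorem of Selberg \cite{Se1}, and we follow his argument. Choose $\delta$ with $C_0/\log(1/\delta)\leq\kappa/4$, then $m$ with $4C_1/(m\delta^2)\leq\kappa/4$. Let $H$ exceed the numbers $h_j$ of proposition \ref{key} (ii). If $Z_\psi$ has no zero in $[t,t+H/\ell]$, the numbers $\xi_\psi(t+h_j/\ell)$ are all nonnegative or all nonpositive. So either half of them at least have modulus less than $\delta$, or their sum has modulus at least $m\delta/2$. By Markov's inequality, these events have probabilities at most $\kappa/2+o(1)$ and $\kappa/4+o(1)$.

\begin{prop}\label{zeros} Let $F$ be as in theorem \ref{main} and let $A,\eta>0$. Let ${\mathcal Z}$ be the set of $t\in[T,2T]$ such that $|F(\half+it)|\geq e^{AV}$ and $F(\half+it')=0$ for some $t'\in[t,t+\eta/\ell]$. There is $c>0$ such that $\PP({\mathcal Z})\geq c$ for all large $T$.
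\end{prop}

\begin{proof} By 5.a, $U_F=U_{\varphi_1}+\cdots+U_{\varphi_d}$ converges in law to a centred Gaussian variable of variance at least $1$. So there is $c_0>0$ with $\PP(U_F\geq A+1)\geq3c_0$ for large $T$. Take $H$ from 7.b for $\varphi_1$ and $\kappa=c_0$, and increase it so that $H=n\eta$ with $n$ an integer. Put $t_k=t+k\eta/\ell$ for $0\leq k<n$. By theorem B and 5.b, with probability $1-o(1)$ all the $t_k$ lie in $[T,2T]$ and satisfy
$$\log|F(\half+it_k)|\geq V\,(U_F(t)-1).$$
Hence, with probability at least $c_0$, we have $|F(\half+it_k)|\geq e^{AV}$ for every $k$, and one of the intervals $[t_k,t_k+\eta/\ell]$ contains a zero. Then some $t_k$ belongs to ${\mathcal Z}$, so $n\,\PP({\mathcal Z})\geq c_0$.
\end{proof}
\end{secc}

\begin{secc}\rm \label{sdirections} We turn to the directions. In the next statement $A$ does not depend on $\kappa$, which will allow us to combine it with proposition \ref{zeros}.

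\begin{prop}\label{directions} Let $0<\eps<1$. There is $A>0$ such that for every $\kappa>0$ there is an integer $m$ with the following property. Let $\psi_1,\ldots,\psi_m\in\Psi$ have pairwise distinct types. Let ${\mathcal D}$ be the set of $t\in[T,2T]$ such that for every $\alpha\in\R$ there is $j$ with
$$|L(\half+it,\psi_j)|\geq e^{-AV}\quad\text{and}\quad \arg L(\half+it,\psi_j)\in[\alpha-\eps,\alpha+\eps]\pmod{2\pi}.$$
Then $\limsup_{T\to\infty}\PP({\mathcal D})\geq1-\kappa$.
\end{prop}

\begin{proof} Let $\alpha_j=\arg L(\half+it,\psi_j)\in\R/2\pi\Z$, which is defined for almost every $t$. It equals $-\vartheta_j$ or $\pi-\vartheta_j$, according to the sign of $Z_{\psi_j}$. Consequently
\begin{equation}\label{odd}
|\xi_j|\,e^{-ir\alpha_j}=\xi_j\,e^{ir\vartheta_j}\qquad\text{for odd } r .
\end{equation}
Put $\sigma=\eps/2\pi$. Choose $A_0>0$ so that a standard Gaussian variable is at most $-A_0$ with probability at most $\sigma/8$, and set $A=A_0+1$. Given $\kappa$, choose $0<\delta<1$ with $C_0/\log(1/\delta)\leq\kappa\sigma/16$. Let $\nu_t$ be the measure on $\R/2\pi\Z$ obtained by placing a mass $|\xi_j|/m$ at $\alpha_j$ for each $j$ with $U_j>-A_0$. We show that for most $t$ this measure charges every arc or its opposite, and then that it is almost invariant under the half turn.

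\vspace{0.2cm}

\noindent {\it Opposite arcs.} By the Erd\H{o}s--Tur\'an inequality there are $K$ and $\eps_1>0$, depending only on $\eps$, such that if
$$S(t):=\sum_{k=1}^K\Big|\frac1m\sum_{j=1}^m e^{2ik\vartheta_j(t)}\Big|^2\leq\eps_1,$$
then every arc of length $\eps$ of $\R/\pi\Z$ contains $\alpha_j \bmod \pi$ for at least $\sigma m$ indices $j$. Let $j\neq l$. By (\ref{stirling}), the mean $\E\, e^{2ik(\vartheta_j-\vartheta_l)}$ is $o(1)$ if $q_j\neq q_l$. If $q_j=q_l$, then $\tau_j\neq\tau_l$ and the mean is a constant times $T^{ik(\tau_j-\tau_l)}$, plus $o(1)$. Thus $\E S$ is, up to $o(1)$, a real trigonometric sum in $\log T$ with mean value $K/m$. It follows that
\begin{equation}\label{e1}
\liminf_{T\to\infty}\PP(S>\eps_1)\leq\frac{K}{\eps_1m}.
\end{equation}
By 5.a and Chebyshev's inequality,
\begin{equation}\label{e2}
\limsup_{T\to\infty}\PP\big(\#\{j:U_j\leq-A_0\}>\sigma m/4\big)\leq\frac{64}{\sigma^2m},
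\end{equation}
and by 7.a and Markov's inequality,
\begin{equation}\label{e3}
\limsup_{T\to\infty}\PP\big(\#\{j:|\xi_j|<\delta\}>\sigma m/4\big)\leq\frac\kappa4 .
\end{equation}
We take $m$ so large that the right sides of (\ref{e1}) and (\ref{e2}) are at most $\kappa/4$. Outside these three events, every arc $I\subset\R/2\pi\Z$ of length $\eps$ satisfies
\begin{equation}\label{pair}
\nu_t(I)+\nu_t(I+\pi)\geq\sigma\delta/2 .
\end{equation}

\noindent {\it The half turn.} For odd $r$, (\ref{odd}) gives
$$\hat\nu_t(r):=\int e^{-iru}\,d\nu_t(u)=\frac1m\sum_{j=1}^m e^{ir\vartheta_j}\,\xi_j\,{\bf 1}_{U_j>-A_0}.$$
Polynomials are dense in $L^2$ of the Gaussian measure. Given $\eps_2>0$, take a real polynomial $w$ at distance at most $\eps_2$ from the indicator of $(-A_0,\infty)$ in that space. By 5.a,
$$\limsup_{T\to\infty}\E\,|w(U_j)-{\bf 1}_{U_j>-A_0}|^2\leq\eps_2^2 .$$
Proposition \ref{key} (i) and the Cauchy--Schwarz inequality then yield, for every odd $r$,
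\begin{equation}\label{fourier}
\limsup_{T\to\infty}\E\,|\hat\nu_t(r)|\leq\sqrt{C_w/m}+\eps_2\sqrt{C_1}.
\end{equation}

Fix a smooth function $b:\R/2\pi\Z\to[0,1]$, equal to $1$ on $[-\eps/2,\eps/2]$ and supported in $[-\eps,\eps]$. Then
$$b(u)-b(u+\pi)=\sum_{r\ \rm odd}b_re^{-iru},\qquad \sum|b_r|<\infty .$$
Let $R(t)=\sum|b_r||\hat\nu_t(r)|$. Since $\E|\hat\nu_t(r)|\leq\sqrt{C_1}+o(1)$ uniformly in $r$, we may sum (\ref{fourier}) over $r$ with the weights $|b_r|$. Choose first $\eps_2$ small, then $w$, and then $m$ large, so that $\limsup\E R\leq\kappa\sigma\delta/8$. None of these choices depends on the $\psi_j$. We obtain
\begin{equation}\label{e4}
\limsup_{T\to\infty}\PP(R\geq\sigma\delta/2)\leq\frac\kappa4 .
\end{equation}

Let $t$ lie outside the events in (\ref{e1}), (\ref{e2}), (\ref{e3}) and (\ref{e4}). Suppose that $\nu_t([\alpha-\eps,\alpha+\eps])=0$ for some $\alpha$. Applying (\ref{pair}) to $I=[\alpha-\eps/2,\alpha+\eps/2]$, we get
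$$R(t)\geq\Big|\int\big(b(u-\alpha)-b(u-\alpha+\pi)\big)\,d\nu_t(u)\Big|\geq\nu_t(I+\pi)\geq\sigma\delta/2,$$
which is excluded. So every arc $[\alpha-\eps,\alpha+\eps]$ contains some $\alpha_j$ with $U_j>-A_0$. By theorem B, outside a further event of probability $o(1)$, every such index satisfies $|L(\half+it,\psi_j)|\geq e^{-AV}$. Adding the probabilities along a sequence of $T$ that realizes the lower limit in (\ref{e1}) finishes the proof.
\end{proof}
\end{secc}

\begin{secc}{\it Proof of theorem \ref{main}.} \rm Let $z_0$ be the centre of $D$ and $\rho\leq|z_0|$ its radius. Put
$$\eps=\frac{\rho}{3|z_0|},\qquad \eta=\frac{\eps}{d+1}.$$
Take $A$ from proposition \ref{directions}. Take $c$ from proposition \ref{zeros}, applied with $A+1$ and $\eta$. Finally take $m$ from proposition \ref{directions} with $\kappa=c/3$.

If the theorem fails, there are $\psi_1,\ldots,\psi_m$ of pairwise distinct types such that none of the functions $F_j(s)=F(s)L(s,\psi_j)$ frequents $D$. By the two propositions, there are arbitrarily large $T$ with $\PP({\mathcal Z}\cap{\mathcal D})\geq c/2$.

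Let $t\in{\mathcal Z}\cap{\mathcal D}$, and use the definition of ${\mathcal D}$ with $\alpha=\arg z_0-\arg F(\half+it)$. We find $j$ such that the argument of $F_j(\half+it)$ is within $\eps$ of $\arg z_0$ and, for $T$ large,
$$|F_j(\half+it)|\geq e^{V}>|z_0| .$$
Since $t\in{\mathcal Z}$, we have $F_j(\half+it')=0$ for some $t'\in(t,t+\eta/\ell]$. Let $u\in(t,t')$ be the first point where $|F_j(\half+iu)|=|z_0|$. On $[t,u]$ the curve of $F_j$ is the product of $e^{-i\Theta}$ and of a real continuous function without zeros, where
$$\Theta=\vartheta_{\varphi_1}+\cdots+\vartheta_{\varphi_d}+\vartheta_{\psi_j},\qquad |\Theta'|\leq(d+1)\ell .$$
Its argument therefore changes by at most $(d+1)\eta=\eps$ between $t$ and $u$. So
$$|F_j(\half+iu)-z_0|\leq2\eps|z_0|<\rho .$$
Thus, inside $(t,t+\eta/\ell]$, the curve of $F_j$ visits $D$ and then passes through $0\notin D$.

One index $j$ works for a set of $t$ of measure at least $cT/(2m)$. This set contains at least $cT\ell/(4m\eta)$ points at mutual distances greater than $\eta/\ell$. The corresponding visits are separated by zeros, so
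$$N(F_j,D,3T)\geq\frac{c}{4m\eta}\,T\log T .$$
The same $j$ occurs for an unbounded set of $T$, and then $F_j$ frequents $D$. This is a contradiction. \carre
\end{secc}

\vspace{0.3cm}

\noindent {\sc Appendix:} {\sl Proof of proposition \ref{key}}.

\vspace{0.2cm}

For $\psi,\psi'\in\Psi$ put
$$\Delta(\psi,\psi')=\sum_{p\leq T}\frac{|\psi(p)-\psi'(p)|^2}{p}.$$
Let $\psi_j(n)=\chi_j(n)n^{-i\tau_j}$ for $1\leq j\leq m$. The characters are fixed, and the $\tau_j$ are bounded but may depend on $T$. Assume either that $r$ is odd, or that $r=0$ and all the $q_j$ are equal. We shall prove that
\begin{equation}\label{general}
\E\,\Big|\sum_{j=1}^m e^{ir\vartheta_j}\xi_j\,w(U_j)\Big|^2\leq C'm+C''\sum_{j\neq l}e^{-\Delta(\psi_j,\psi_l)/8}+o(1),
\end{equation}
where $C'$ depends only on $w$, and $C''$ only on $w$, $r$ and the conductors.

This gives the proposition with $C_w=C'+1$. In case (i), $\Delta(\psi_j,\psi_l)\to\infty$ by (\ref{orth}). In case (ii), take $r=0$, $w=1$, $h_j=jh$ and $\psi_j(n)=\psi(n)n^{-ih_j/\ell}$, so that $\xi_j(t)=\xi_\psi(t+h_j/\ell)$. By Mertens' theorem,
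$$\lim_{T\to\infty}\Delta(\psi_j,\psi_l)=2\int_0^1\frac{1-\cos((j-l)hy)}{y}\,dy .$$
For $j\neq l$ this tends to infinity with $h$, so it is enough to take $h$ large in terms of $m$.

\vspace{0.2cm}

To prove (\ref{general}), we first smooth theorem A. Fix a smooth nonincreasing function $G$ with $G(y)+G(-y)=1$, and $G(y)=0$ for $y\geq1/20$. For $\lambda\in[0.49,0.51]$ put
$$B_{\psi,\lambda}(t)=\Big(\sum_{n\geq 1}\frac{\psi(n)}{n^{1/2+it}}\,G\Big(\frac{\log n}{\ell}-\lambda\Big)\Big)\,|M_\psi(\half+it)|^2\,w(U_\psi(t)).$$
Let
$$\lambda_j(t)=\frac1{2\ell}\log\frac{q_j(t+\tau_j)}{2\pi},\qquad B_j(t)=B_{\psi_j,\lambda_j(t)}(t).$$
For large $T$ we have $\lambda_j(t)\in[0.49,0.51]$ on $[T/2,3T]$. Apply theorem A with $N_1=T^{\lambda_j(t)+y}$ and $N_2=T^{\lambda_j(t)-y}$, and integrate against the even probability density $-G'(y)$. Both sums acquire the weight $G(\log n/\ell-\lambda_j(t))$, and the error is $O(T^{-1/5})$. Trivially $|M_{\psi_j}(\half+it)|^2\ll T^{1/100}$ and $|w(U_j)|\leq T^{o(1)}$. Hence
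$$\xi_j\,w(U_j)=2\re\big(e^{i\vartheta_j}B_j\big)+o(1)$$
uniformly on $[T,2T]$. Since $B_j\ll T^{1/3}$, formula (\ref{stirling}) gives
$$e^{ir\vartheta_j}\xi_j\,w(U_j)=e^{i(1+r)(\theta+\omega_j)}B_j+\overline{e^{i(1-r)(\theta+\omega_j)}B_j}+o(1).$$
The function $\theta$ does not depend on $j$. So it suffices to prove a bound of the form (\ref{general}) for
\begin{equation}\label{smooth}
\frac1T\int W\Big(\frac tT\Big)\,\Big|\sum_{j=1}^m e^{2ik\omega_j(t)}B_j(t)\Big|^2dt,\qquad k=\frac{1\pm r}2,
\end{equation}
where $W\geq{\bf 1}_{[1,2]}$ is a fixed smooth function supported in $[1/2,3]$.

Open the square and consider the term of indices $(j,l)$. Up to a constant of modulus one,
$$e^{2ik(\omega_j-\omega_l)}=u^{-it}\,t^{ik(\tau_j-\tau_l)},\qquad u=(q_l/q_j)^k .$$
By our assumption on $r$ the number $u$ is rational, and $u=1$ if $j=l$. Expand all the Dirichlet polynomials in $B_j\overline{B_l}$. The integrand becomes a sum of at most $T^2$ terms $\Phi(t)(n_1/n_2)^{it}$, where $n_1,n_2$ are positive integers at most $T^{0.56+0.02+o(1)}\leq T^{0.6}$. Each $\Phi$ is supported in $[T/2,3T]$, and its $n$-th derivative is $O_n(T^{-n})$. If $n_1\neq n_2$, then $|\log(n_1/n_2)|\geq T^{-0.6}$, and repeated integration by parts shows that all these terms together contribute $o(1)$. The terms with $n_1=n_2$ are exactly those that survive when $n^{-it}$ is replaced by $X(n)$ and the expectation is taken. Write $B_{\psi,\lambda}(X)$ for the result of this replacement. The term $(j,l)$ of (\ref{smooth}) then has modulus at most
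$$\Big(\int W\Big)\,\sup_{\lambda,\lambda'}\Big|{\bf E}\Big[X(u)\,B_{\psi_j,\lambda}(X)\,\overline{B_{\psi_l,\lambda'}(X)}\Big]\Big|+o(1).$$
So (\ref{general}) is a consequence of the following estimate.

\begin{lemma} Let $u$ be a positive rational number. There is a constant $C(w,u)$ such that, for $T$ large in terms of $u$, all $\psi,\psi'\in\Psi$ and all $\lambda,\lambda'\in[0.49,0.51]$,
$$\Big|{\bf E}\Big[X(u)\,B_{\psi,\lambda}(X)\,\overline{B_{\psi',\lambda'}(X)}\Big]\Big|\leq C(w,u)\,e^{-\Delta(\psi,\psi')/8}.$$
\end{lemma}

\begin{proof} We turn the smooth sums into Euler products by Fourier inversion, as is done for sieve weights in \cite[Appendix D]{GT}. Besides the two polynomial factors, the product contains six sums. Each has a real weight $f(\log n/\ell)$, where $f$ is $g$, $G(\cdot-\lambda)$ or $G(\cdot-\lambda')$. Only nonnegative arguments of $f$ matter, so after multiplication by a fixed cutoff we may assume that $f$ has compact support. Then
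$$f\Big(\frac{\log n}{\ell}\Big)=\int_\R\hat f(v)\,n^{-iv/\ell}\,dv,$$
where $\hat f$ is rapidly decreasing, uniformly in $\lambda,\lambda'$. The six sums are unchanged if we restrict them to integers with no prime factor above $T$. Each of them thus becomes an integral of a finite Euler product. For instance, the main sum and the mollifier attached to $\psi$ become
$$\int_\R\hat f(v)\prod_{p\leq T}\Big(1-\frac{\psi(p)X(p)}{p^{1/2+iv/\ell}}\Big)^{\gamma}dv$$
with $\gamma=-1$ and $\gamma=1/2$ respectively. For the polynomial factors we use
$$w(U)=\frac1{2\pi i}\oint_{|y|=1}e^{yU}\sum_{n\geq0}w^{(n)}(0)\,y^{-n-1}\,dy .$$

By independence, the expectation is now an integral, over $v=(v_1,\ldots,v_6)\in\R^6$ and $|y|=|y'|=1$, of a kernel rapidly decreasing in $v$ times
$$\Pi=\prod_{p\leq T}{\bf E}\big[X(p)^{\operatorname{ord}_p(u)}K_p\big].$$
Here
$$K_p=\exp\Big(\frac{a_pX(p)+b_p\overline{X(p)}}{\sqrt p}+\frac{a_p'X(p)^2+b_p'\overline{X(p)}^{\,2}}{p}+O(p^{-3/2})\Big).$$
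The coefficients $a_p,b_p,a_p',b_p'$ do not depend on $X$. They are absolutely bounded, as is the implied constant, and
\begin{align*}
a_p&=\psi(p)\big(p^{-iv_1/\ell}-\half p^{-iv_2/\ell}\big)-\half\psi'(p)p^{-iv_3/\ell}+\frac{y\psi(p)+y'\psi'(p)}{2V}{\bf 1}_{p\leq x},\\
b_p&=\overline{\psi'(p)}\big(p^{-iv_4/\ell}-\half p^{-iv_5/\ell}\big)-\half\overline{\psi(p)}p^{-iv_6/\ell}+\frac{y\overline{\psi(p)}+y'\overline{\psi'(p)}}{2V}{\bf 1}_{p\leq x}.
\end{align*}
The finitely many factors of $\Pi$ with $\operatorname{ord}_p(u)\neq0$ are $O(1)$. For the others,
$${\bf E}K_p=1+\frac{a_pb_p}{p}+O(p^{-3/2}),\qquad\text{so}\qquad |{\bf E}K_p|\leq\exp\Big(\frac{\re(a_pb_p)}p+O(p^{-3/2})\Big).$$
Put $\delta_p=\half(\psi(p)-\psi'(p))$ and $\eps_p=\min(1,|v|\log p/\ell)+1/V$. Then $a_p=\delta_p+O(\eps_p)$ and $b_p=-\overline{\delta_p}+O(\eps_p)$, whence
$$\re(a_pb_p)\leq-\half|\delta_p|^2+O(\eps_p^2).$$
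Splitting the primes at $T^{1/(2+|v|)}$ and using Mertens' estimates, we find
$$\sum_{p\leq T}\frac{\eps_p^2}{p}\ll\log(2+|v|).$$
Since $\half\sum_{p\leq T}|\delta_p|^2/p=\Delta(\psi,\psi')/8$, we conclude that
$$|\Pi|\ll_u(2+|v|)^{C}\,e^{-\Delta(\psi,\psi')/8}$$
with $C$ absolute. The rapid decay of the kernel absorbs the power of $2+|v|$. This proves the lemma, and with it proposition \ref{key}.
\end{proof}

\frenchspacing
\end{document}
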